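\documentclass[12pt,a4paper]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newcommand\R{\mathbb{R}}
\newcommand\cH{\mathcal{H}}
\newcommand\cE{\mathcal{E}}
\newcommand\eps{\varepsilon}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Nonlocal model of Ostwald ripening]{Convergence to self-similarity in the Lifshitz--Slyozov--Wagner model\\ of Ostwald ripening}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In the Lifshitz--Slyozov--Wagner model, a continuum of ordinary differential equations is coupled through one scalar mean field. We prove that a coarsening solution converges to a self-similar one whenever the initial size distribution belongs to the Weibull or the Gumbel class of extreme value theory. Neither smoothness nor closeness to self-similarity is assumed. The Weibull case is the conjecture of Niethammer and Pego. In the Gumbel case, which includes exponential, Gaussian and log-normal data, the limit is the classical profile predicted in 1961. For compactly supported data, our conditions are also necessary.
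\end{abstract}
\maketitle

\section{Introduction}

\subsection{Mean-field theory of Ostwald ripening}

In the late stage of a phase separation, large particles of the new phase grow at the expense of small ones. In the theory of Lifshitz and Slyozov \cite{LS} and Wagner \cite{W} (LSW), the particles interact only through a spatially constant supersaturation. The theory predicts that the size distribution becomes self-similar, with a universal profile, and that the cube of the mean radius grows linearly in time with a universal coefficient.

The model has in fact a one-parameter family of self-similar solutions. Their distribution functions have compact support. At its end they vanish either like a power $p\in(0,\infty)$ or to infinite order, and the case $p=\infty$ is the LSW profile. Which of them is approached, if any, depends on the initial distribution of the largest particles \cite{CP,GMS,NP99}.

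Niethammer and Pego \cite{NP99,NP01} proved that compactly supported data can be attracted by the profile with finite $p$ only if they are regularly varying with exponent $p$ at the end of their support. They conjectured that this condition is sufficient, and confirmed this for small $p$ and nearly self-similar data. Niethammer and Vel\'azquez obtained local stability for all finite $p$ and global stability when $p$ is not too large \cite{NVa}. For $p=\infty$, they found a necessary condition and a local stability result \cite{NVb}. Conlon \cite{C} proved bounds on the coarsening rate, and Conlon and Niethammer \cite{CN} proved convergence of time averages for compactly supported data.

The strongest global result known to us is due to Conlon and Dabkowski \cite{CD}. It concerns the model with conserved volume, finite $p$, and compactly supported densities satisfying a pointwise condition at the end of the support which is stronger than regular variation. As far as we know, global convergence to the LSW profile itself has remained open, as has convergence for data with unbounded support. For the original model with conserved total mass, see also \cite{CGV}.

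\subsection{Problem formulation}

We rank the particles by size and label them by $\ell>0$, so that the number of particles with labels greater than $\ell$ is $e^{-\ell}$. The volumes $v=v(\ell,t)$ and the mean field $\theta=\theta(t)$ satisfy
\begin{align}
&v_t=\theta v^{1/3}-1\qquad\text{as long as } v>0,\label{eq1}\\
&\eps\theta(t)+\int_0^\infty v(\ell,t)e^{-\ell}\,d\ell=1,\label{eq2}\\
&v(\ell,0)=v_0(\ell).\label{ini}
\end{align}
A volume which reaches zero remains zero. The function $v_0$ is positive, nondecreasing and left-continuous, and $\int_0^\infty v_0e^{-\ell}d\ell\le1$, with equality if $\eps=0$. Every size distribution with finite number and volume takes this form after scaling. The case $\eps>0$ is the original model of \cite{LS}, and $\eps=0$ is the model with conserved volume.

A \emph{solution} consists of a locally bounded measurable $\theta\geq0$ and the corresponding $v$, such that \eqref{eq2} holds for all $t$. See \cite{NP00,NP05} for existence and uniqueness. We write
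\[
\varphi(w,t)=\int_{\{\ell\,:\,v(\ell,t)>w\}}e^{-\ell}\,d\ell,\qquad N(t)=\varphi(0,t),\qquad m(t)=\int_0^\infty ve^{-\ell}\,d\ell .
\]

For $\gamma\le0$, put $\kappa_\gamma=2-3\gamma$ and
\begin{equation}\label{Phi}
\Phi_\gamma(x)=\exp\Big(-\int_0^{x^{1/3}}\frac{3r^2\,dr}{(1-r)(\kappa_\gamma-r-r^2)}\Big)\quad\text{for } 0\le x<1 .
\end{equation}
Let $\Phi_\gamma(x)=0$ for $x\ge1$, and $\mu_\gamma=\int_0^1\Phi_\gamma\,dx$. The self-similar solutions mentioned above are
\[
\varphi(w,t)=\frac{\kappa_\gamma}{\mu_\gamma t}\,\Phi_\gamma\Big(\frac{\kappa_\gamma w}{t}\Big),\qquad
\theta(t)^3=\frac{(\kappa_\gamma+1)^3}{\kappa_\gamma^2\,t},
\]
with $p=-1/\gamma$. In particular, $\Phi_0$ is the LSW profile.

Let $E_\gamma(s)=(e^{\gamma s}-1)/\gamma$ for $\gamma<0$ and $E_0(s)=s$. Our assumption on the data is that, for some positive function $\alpha$,
\begin{equation}\label{D}
\lim_{\ell\to\infty}\frac{v_0(\ell+s)-v_0(\ell)}{\alpha(\ell)}=E_\gamma(s)\qquad\text{for all } s\in\R .
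\end{equation}
This says that the initial distribution lies in the domain of attraction of the extreme value law of index $\gamma$ \cite[Theorems 1.1.6 and 1.2.1]{dHF}. For $\gamma<0$ (the Weibull class), it is exactly the condition of Niethammer and Pego with $p=-1/\gamma$. For $\gamma=0$ (the Gumbel class), it allows both bounded and unbounded $v_0$. It then covers exponential, gamma, Gaussian and log-normal tails, of the volumes or of the radii.

\subsection{Content of the paper}

Assuming \eqref{D}, we first establish the following facts.
\begin{itemize}
\item Unless the particles dissolve completely, their number is of order $1/t$ (Proposition \ref{prop:bounds}).
\item The rescaled solutions accumulate on a compact family of solutions defined for all logarithmic times (Proposition \ref{prop:comp}).
\item This family has only one element (Proposition \ref{prop:liouville}).
\end{itemize}
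They lead to the main result, Theorem \ref{thm:main}: the solution converges to the self-similar solution of index $\gamma$. In Appendix \ref{app}, we show that \eqref{D} is necessary when $v_0$ is bounded. Hence, among compactly supported data, the domain of attraction of every self-similar solution is determined.

\begin{rem}[Related methods]
Our argument shares some elements with the one by which Marciniak-Czochra, H\"arting, Karch and Suzuki \cite{MHKS} found unbounded spikes in another continuum of ordinary differential equations coupled through one scalar. The common coupling preserves the order of the values, and the mass bound then limits every value below the maximum. The competition is read off from the equation for the quotient of the solution and its maximum. Here, we apply this quotient to \emph{limits} of rescaled solutions, which turn out to have a finite maximum even if $v_0$ is unbounded.

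In LSW theory, normalization by the largest particle goes back to \cite{NP99}. Concavity of the flow was exploited in \cite{C}, and comparison with quadratic vector fields in \cite{CN}. The inequality in Lemma \ref{lem:flow} is the Koebe principle of one-dimensional dynamics \cite{dMvS}. Testing the equation at extrema of the time history is an idea from delay equations \cite{Y}, which was brought to this model in \cite{CD} together with optimal control arguments. Lemma \ref{lem:comp} obtains the required sign from one differential inequality, which also works for $p=\infty$.
\end{rem}

\section{Model of Ostwald ripening}

The letters $c,C$ denote positive constants independent of time, and $A\asymp B$ means $cB\le A\le CB$.

\subsection{Preliminary properties of solutions}

Write $N(t)=e^{-\ell_0(t)}$. The function $\ell_0$ is nondecreasing, and the particles present at time $t$ are those with $\ell>\ell_0(t)$. Averages over them are denoted by
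\[
\langle f\rangle=\int_{\ell_0}^\infty f(\ell)\,e^{-(\ell-\ell_0)}\,d\ell .
\]
Integrating \eqref{eq1} over the labels gives, for almost all $t$,
\begin{equation}\label{theta}
\eps\dot\theta=-\dot m=N\big(1-\theta\langle v^{1/3}\rangle\big).
\end{equation}
If $\eps=0$, we take $\theta=1/\langle v^{1/3}\rangle$ for every $t$. Since $v$ is nondecreasing in $\ell$ and $m\le1$, we have
\begin{equation}\label{cap}
v(\ell,t)\le e^{\ell}.
\end{equation}

Let $h_t(y)$ be the solution of \eqref{eq1} with initial value $y\ge0$, so that $v(\ell,t)=h_t(v_0(\ell))$. Put $z(t)=\sup\{y:h_t(y)=0\}$.

\begin{lemma}\label{lem:flow}
The function $z$ is continuous and nondecreasing. The map $h_t$ is continuous, and it is smooth, increasing and concave on $(z(t),\infty)$. There, $n=-h_t''/h_t'$ satisfies
\begin{equation}\label{koebe}
\partial_t n=\frac23\,\frac{\partial_t h_t'}{h_t}\ge0,\qquad 0\le n\le\frac{2}{y-z(t)} .
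\end{equation}
\end{lemma}

\begin{proof}
On $(z(t),\infty)$, we have $\partial_th'=\frac13\theta h^{-2/3}h'$. Thus $h'\ge1$ and $\partial_t n=\frac29\theta h^{-5/3}h'$, which is the first formula. The Schwarzian derivative $S=-n'-\frac12n^2$ vanishes at $t=0$, and
\[
\partial_tS=\tfrac{10}{27}\,\theta h^{-8/3}(h')^2\ge0 .
\]
Hence $n'\le-\frac12n^2$, and integration over $(z(t),y)$ gives the upper bound on $n$.

Since $\theta$ is locally bounded, a sufficiently small volume can only decrease. This gives the continuity of $h_t$ at $z(t)$. Finally, $h_t(y)\ge y-z(t)$ and $v_t\ge-1$ imply $0\le z(t')-z(t)\le t'-t$ for $t<t'$.
\end{proof}

\subsection{Bounds on the coarsening rate}

For $K\ge1$, let $\cH$ be the set of all $H\in C[0,\infty)\cap C^1(0,\infty)$ such that
\begin{equation}\label{H}
\begin{gathered}
H'\text{ is nonincreasing},\qquad y^2H'(y)\text{ is nondecreasing},\\
H'(1)\ge1/K,\qquad 0\le H(y)\le Ky^{1/K}\quad\text{for }0\le y\le1 .
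\end{gathered}
\end{equation}
These conditions imply
\[
K^{-1}\min\{y,1\}\le H(y)\le K\max\{y,1\},\qquad H'(y)\ge K^{-1}\min\{1,y^{-2}\}.
\]
They also make $H'$ locally Lipschitz on $(0,\infty)$, uniformly in $H$. Thus $\cH$ is compact in $C_{\rm loc}[0,\infty)\cap C^1_{\rm loc}(0,\infty)$.

\begin{prop}\label{prop:bounds}
Assume \eqref{D} with $\gamma\le0$. Then either $m(t)\to0$ or $m(t)\to1$. The first case can occur only if $\eps>0$ and $v_0$ is bounded. In the second case, there is $K$ such that, for all large $t$,
\[
|\ell_0(t)-\log t|\le K,\qquad \theta(t)\asymp t^{-1/3},
\]
and
\begin{equation}\label{rep}
v(\ell_0(t)+s,t)=m(t)\,e^{\ell_0(t)}H_t\big(y_t(s)\big)\qquad\text{for } s>0 .
\end{equation}
Here, $H_t\in\cH$, $0<y_t(s)\le Ce^{s/2}$, and $y_t\to E_\gamma$ uniformly on bounded intervals as $t\to\infty$.
\end{prop}

\begin{proof}
\emph{Step 1: the number of particles tends to zero.}
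If $\theta\ge\delta>0$ for all large $t$, then at those times all volumes are at most $\delta^{-3}$. Indeed, a larger one would grow without bound, contrary to \eqref{cap}. As $v\ge v_0-t$, the function $v_0$ is then bounded. This applies if $m\to0$, since then $\eps>0$ and $\theta\to1/\eps$. From now on, assume that $m$ does not tend to zero. In particular, $N>0$ at all times.

For $\ell_0(t)<\ell_1<\ell_2$, the difference $d=v(\ell_2,t)-v(\ell_1,t)$ satisfies
\begin{equation}\label{diff}
\dot d\ge\tfrac13\,\theta\, e^{-2\ell_2/3}\,d,\qquad d\le e^{\ell_2}.
\end{equation}
Suppose that $N\ge N_\infty>0$. Since $N\langle v^{1/3}\rangle\le m^{1/3}\le1$, equation \eqref{theta} gives $\eps\dot\theta\ge N_\infty-\theta$. So $\theta\ge N_\infty/2$ for large $t$. By \eqref{D}, there are labels $\ell_2>\ell_1>-\log N_\infty$ with $v_0(\ell_2)>v_0(\ell_1)$, and they contradict \eqref{diff}. Hence $N\to0$.

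\emph{Step 2: the representation \eqref{rep}.}
By monotonicity, the convergence in \eqref{D} is locally uniform. Taking $s=1,2$ shows that $\alpha(\ell+1)/\alpha(\ell)\to e^\gamma\le1$. Summing over unit intervals, we get
\[
v_0(\ell+s)-v_0(\ell)\le C\alpha(\ell)e^{s/2}\qquad\text{for large $\ell$ and all $s\ge0$}.
\]
With $\alpha=\alpha(\ell_0(t))$, define
\[
y_t(s)=\frac{v_0(\ell_0+s)-z(t)}{\alpha},\qquad H_t(y)=\frac Nm\,h_t\big(z(t)+\alpha y\big).
\]
Then \eqref{rep} holds. Since $v_0(\ell_0)\le z(t)<v_0(\ell_0+s)$ for all $s>0$, the functions $y_t$ have the stated properties.

By Lemma \ref{lem:flow}, $H_t(0)=0$ and $H_t$ satisfies the first line of \eqref{H}. Concavity gives
\[
H_t(1)\min\{y,1\}\le H_t(y)\le H_t(1)\max\{y,1\}.
\]
Together with $\int_0^\infty H_t(y_t(s))e^{-s}ds=1$, this yields
\begin{equation}\label{mean}
H_t(1)\asymp1,\qquad \langle v^{1/3}\rangle\asymp(m/N)^{1/3}\qquad\text{for large } t.
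\end{equation}

\emph{Step 3: $m\to1$.}
Let $\eps>0$ and $\delta\in(0,1)$. By \eqref{theta}, \eqref{mean} and Step 1, at late times we have $\dot m>0$ whenever $1-\delta\le m\le1-\delta/2$. Thus either $m\ge1-\delta$ for all large $t$, or $m<1-\delta/2$ for all large $t$. In the latter case $\theta\ge\delta/(2\eps)$, so the volumes are bounded by Step 1. Then $m\le CN\to0$, which has been excluded.

\emph{Step 4: the size of the mean field.}
For large $t$, use the continuity of $z$ to choose $t_1<t$ with $z(t_1)=v_0(\ell_0(t)-1)$. By \eqref{D},
\begin{equation}\label{t1}
\ell_0(t)-1\le\ell_0(t_1)\le\ell_0(t)-\tfrac12,\qquad z(t)-z(t_1)\ge c\,\alpha(\ell_0(t)).
\end{equation}
In particular, $t_1\to\infty$ as $t\to\infty$, and $N\asymp N(t)$ on $[t_1,t]$. By Step 2, the particle with label $\ell_0(t)-\frac14$ has volume at least $c/N(t)$ at time $t_1$. It has vanished by time $t$, and $v_t\ge-1$. Therefore
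\begin{equation}\label{lower}
t-t_1\ge c/N(t).
\end{equation}

We claim that $\theta(t)\asymp N(t)^{1/3}$. For $\eps=0$, this is \eqref{mean}. For $\eps>0$, equations \eqref{theta} and \eqref{mean} give
\[
cN(t)-CN(t)^{2/3}\theta\le\eps\dot\theta\le CN(t)-cN(t)^{2/3}\theta\qquad\text{on }[t_1,t].
\]
The claim follows by integration, because $0\le\theta(t_1)\le1/\eps$ and, by \eqref{lower}, $N(t)^{2/3}(t-t_1)\ge cN(t)^{-1/3}$.

\emph{Step 5: $H_t\in\cH$.}
Let $0<y\le1$ and $w=z(t)+\alpha y$, so that $h_t(w)\le C/N(t)$. By Step 4, a volume smaller than $c/N(t)$ decreases throughout $[t_1,t]$. Hence
\[
h_\sigma(w)\ge\min\{h_t(w),c/N(t)\}\ge c\,h_t(w)\qquad\text{for }\sigma\in[t_1,t].
\]
We integrate the first formula in \eqref{koebe} over $[t_1,t]$ and use the second one at time $t_1$. With \eqref{t1}, we find
\[
n(w,t)\le\frac{C}{\alpha}+C\,\frac{h_t'(w)}{h_t(w)} .
\]
In other words, $-H_t''/H_t'\le C_1+C_1H_t'/H_t$ on $(0,1]$ for some constant $C_1$. So $e^{C_1y}H_t^{C_1}H_t'$ is nondecreasing there, and
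\[
H_t(y)^{C_1+1}\le(C_1+1)e^{C_1}H_t(1)^{C_1}H_t'(1)\,y\qquad\text{for } 0\le y\le1 .
\]
Taking $y=1$ gives $H_t'(1)\ge c$. Since $H_t'(1)\le H_t(1)\le C$, the last condition in \eqref{H} follows as well.

\emph{Step 6: the time scale.}
By \eqref{rep} and Step 5, the volumes with labels $\ell_0(t)+1$ and $\ell_0(t)+2$ differ by at least $c/N(t)$ at time $t_1$. By \eqref{diff} and Step 4, their difference grows on $[t_1,t]$ at an exponential rate at least $cN(t)$, while staying below $e^2/N(t)$. Hence $t\le t_1+C/N(t)$. Since $N(t_1)\ge e^{1/2}N(t)$, iteration of this inequality gives $t\le C/N(t)$ for large $t$. The opposite bound is \eqref{lower}.
\end{proof}

\subsection{Limits of rescaled solutions}

Extend $v$ by zero to $\ell\le0$. For $\lambda>0$, set
\[
v^\lambda(\ell,t)=\lambda^{-1}v(\ell+\log\lambda,\lambda t),\quad
\theta^\lambda(t)=\lambda^{1/3}\theta(\lambda t),\quad
\ell_0^\lambda(t)=\ell_0(\lambda t)-\log\lambda .
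\]
This scaling preserves \eqref{eq1} and the total volume.

Fix $\gamma\le0$ and $K$. Let $\cE$ be the set of continuous functions $u\ge0$ on $\R\times(0,\infty)$ with the following two properties. We keep the symbols $\ell_0$, $\theta$ and $\langle\cdot\rangle$ for the quantities attached to $u$.
\begin{itemize}
\item[(E1)] There are a nondecreasing function $\ell_0$ with $|\ell_0(t)-\log t|\le K$ and functions $H_t\in\cH$ such that $u(\ell,t)=0$ for $\ell\le\ell_0(t)$ and
\[
u(\ell_0(t)+s,t)=e^{\ell_0(t)}H_t\big(E_\gamma(s)\big)\qquad\text{for } s\ge0 .
\]
\item[(E2)] For all $t$, we have $\int_\R ue^{-\ell}d\ell=1$. Wherever $u>0$, we have $u_t=\theta u^{1/3}-1$ with $\theta=1/\langle u^{1/3}\rangle$.
\end{itemize}
We equip $\cE$ with locally uniform convergence. It is invariant under the scaling $u\mapsto u^\lambda$.

\begin{prop}\label{prop:comp}
The set $\cE$ is compact. For $u\in\cE$, the functions $\ell_0$ and $\theta$ are continuous. For fixed $\ell>K$, the map $u\mapsto u_\ell(\ell,1)$ is continuous on $\cE$.

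If $v$ is as in the second case of Proposition \ref{prop:bounds}, then every sequence $\lambda\to\infty$ has a subsequence along which $v^\lambda$ converges locally uniformly to some $u\in\cE$. Along it, $\ell_0^\lambda$ and $\theta^\lambda$ converge pointwise to the corresponding quantities for $u$.
\end{prop}

\begin{proof}
We begin with the second part. By \eqref{cap} and the bound on $\theta$, the functions $v^\lambda$ are locally Lipschitz in $t$, uniformly in large $\lambda$. For fixed $t$, formula \eqref{rep} and the compactness of $\cH$ provide a subsequence along which $\ell_0^\lambda(t)$ converges and $v^\lambda(\cdot,t)$ converges locally uniformly to a function of the form in (E1). A diagonal argument gives a continuous limit $u$ satisfying (E1).

The number $\ell_0(t)$ is determined by $u(\cdot,t)$. Therefore $\ell_0^\lambda(t)\to\ell_0(t)$ for every $t$. The same reasoning, applied to $u(\cdot,t_k)$ with $t_k\to t$, shows that $\ell_0$ is continuous. By monotonicity, $\ell_0^\lambda\to\ell_0$ locally uniformly.

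On compact time intervals, $v^\lambda\le Ce^{\ell/2}$, and $v^\lambda=0$ for $\ell\le-C$. Hence $u$ has total volume one, and $B^\lambda=\int(v^\lambda)^{1/3}e^{-\ell}d\ell$ converges locally uniformly to the positive continuous function $B=\int u^{1/3}e^{-\ell}d\ell$. Equation \eqref{theta} becomes
\[
\eps\lambda^{-1/3}\dot\theta^\lambda=e^{-\ell_0^\lambda}-B^\lambda\theta^\lambda .
\]
It follows that $\theta^\lambda\to e^{-\ell_0}/B=1/\langle u^{1/3}\rangle$. This is immediate for $\eps=0$. For $\eps>0$, it follows by variation of constants, since $\theta^\lambda$ is locally bounded. Passing to the limit in the integral form of \eqref{eq1}, we obtain (E2).

The same arguments apply to sequences in $\cE$ and prove the first part. The convergence of $u_\ell$ comes from the compactness of $\cH$ in $C^1_{\rm loc}(0,\infty)$.
\end{proof}

\section{Convergence to self-similar solutions}

\begin{theorem}\label{thm:main}
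Let $\eps\ge0$ and $\gamma\le0$, and let $(v,\theta)$ be a solution of problem \eqref{eq1}--\eqref{ini} whose initial datum satisfies \eqref{D}. If $\eps>0$ and $v_0$ is bounded, assume in addition that $m(t)$ does not tend to zero. Then, as $t\to\infty$,
\begin{equation}\label{lim1}
t\,\varphi\Big(\frac{tx}{\kappa_\gamma},t\Big)\to\frac{\kappa_\gamma}{\mu_\gamma}\,\Phi_\gamma(x)
\end{equation}
uniformly for $x\ge0$ and in $L^1(0,\infty)$, and
\begin{equation}\label{lim2}
t\,\theta(t)^3\to\frac{(\kappa_\gamma+1)^3}{\kappa_\gamma^2}.
\end{equation}
\end{theorem}

The additional assumption cannot be dropped: if $\sup v_0<\eps^3$, all particles vanish in finite time. For $\gamma=0$, relation \eqref{lim2} says that the critical radius $1/\theta$ satisfies $\theta^{-3}\sim4t/27$. In the customary time unit $t/3$, this is the $4/9$ law of \cite{LS}.

The theorem will follow once we know that $\cE$ has only one element. In the lemmas below, all constants are uniform in $u\in\cE$.

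\begin{lemma}\label{lem:max}
For $u\in\cE$, the function $u_*(t)=\sup_\ell u(\ell,t)$ is finite and solves \eqref{eq1}. Moreover, $u_*(t)\asymp t$ and $\dot u_*(t)\asymp1$.
\end{lemma}

\begin{proof}
By (E1), we have $\theta\asymp t^{-1/3}$ and $u_*\ge ct$. Also, for fixed $\ell$,
\[
u(\ell,t)\le Ct\,(1+|\ell-\log t|)\to0\qquad\text{as } t\to0 .
\]
Integrating $(u^{2/3})_t\le\frac23\theta$ from $t=0$, we get $u\le Ct$ for all $\ell$. Letting $\ell\to\infty$ in the integral form of the equation, we find
\[
\dot u_*=\theta u_*^{1/3}-1=\frac{u_*^{1/3}-\langle u^{1/3}\rangle}{\langle u^{1/3}\rangle}.
\]
This is bounded above. It is bounded below because, by the last condition in \eqref{H}, $u\le u_*/2$ for $\ell_0<\ell<\ell_0+c$.
\end{proof}

We now divide the solution by its maximum. For $\ell>\ell_0$, put
\[
r=\Big(\frac{u}{u_*}\Big)^{1/3}\in(0,1),\qquad \tau=\log u_*(t),\qquad \kappa=\frac1{\dot u_*}=\frac{\langle r\rangle}{\langle1-r\rangle}.
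\]
By Lemma \ref{lem:max}, $\tau$ is a time variable ranging over $\R$, and $|\tau-\ell_0|\le C$. Since $\theta u_*^{1/3}=1+1/\kappa$, the quotient satisfies
\[
(r^3)_\tau=(\kappa+1)r-\kappa-r^3=-(1-r)(\kappa-r-r^2).
\]
The nonlocal term becomes additive in the variable
\[
\xi=\int_0^r\frac{3\rho^2\,d\rho}{1-\rho}=-3\log(1-r)-3r-\tfrac32r^2 .
\]
Define functions of $\xi\in(0,\infty)$ by
\[
b(\xi)=(1-r)(2+r),\qquad g(\xi)=-b'(\xi)=\frac{(1+2r)(1-r)}{3r^2}.
\]
Then $\xi$ and $V=\xi_\ell=(r^3)_\ell/(1-r)>0$ solve
\begin{equation}\label{xi}
\xi_\tau=2-\kappa(\tau)-b(\xi),\qquad V_\tau=g(\xi)V .
\end{equation}

Set $\Theta=-3\gamma=\kappa_\gamma-2$ and $U=b+\Theta$. Direct computation gives
\[
\frac gb=\frac{1+2r}{3r^2(2+r)},\qquad
-\frac{g'}{g}=\frac1{3r^2}\Big(1+\frac{2(1-r^2)}{r(1+2r)}\Big),\qquad
(1-r)e^{\xi/3}=e^{-r-r^2/2}.
\]
We record three consequences.
\begin{itemize}
\item[(B1)] The function $g/U=(g/b)\cdot b/(b+\Theta)$ is decreasing.
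\item[(B2)] We have $b(\xi)e^{\xi/3}\to b_\infty=3e^{-3/2}$ as $\xi\to\infty$.
\item[(B3)] For each $\delta>0$, we have $0\le-g'/g-\frac13\le C_\delta e^{-\xi/3}$ for $\xi\ge\delta$.
\end{itemize}

Integration by parts gives $\langle(1-r)V\rangle=\langle(r^3)_\ell\rangle=\langle r^3\rangle$. Also, $(1-r)U=\kappa_\gamma(1-r)-r+r^3$. Subtracting, we obtain
\begin{equation}\label{id}
\big\langle(1-r)\big(V-U(\xi)\big)\big\rangle=(\kappa-\kappa_\gamma)\langle1-r\rangle .
\end{equation}

The next lemma shows that $\kappa-\kappa_\gamma$ has a bounded primitive, which is determined by the largest particles.

\begin{lemma}\label{lem:tip}
For every $u\in\cE$, there is $a\in C^1(\R)$ with $|a|\le C$ and $a'=\kappa-\kappa_\gamma$ which has the following property. As $\ell-\tau\to\infty$, uniformly in $\tau$ and in $u$, we have $\xi\to\infty$ and
\begin{align}
&V\to\Theta,\qquad \Theta(\ell-\tau)-\xi-a(\tau)\to0&&\text{if }\gamma<0,\label{tip1}\\
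&3\log\big(b(\xi)/V\big)-a(\tau)\to0&&\text{if }\gamma=0.\label{tip2}
\end{align}
\end{lemma}

\begin{proof}
Write $s=\ell-\ell_0$, $H=H_t$ and $y_*=E_\gamma(\infty)\in(0,\infty]$. By (E1),
\begin{equation}\label{Vform}
r^3=\frac{H(E_\gamma(s))}{H(y_*)},\qquad
V=(1+r+r^2)\,\frac{H'(E_\gamma(s))\,e^{\gamma s}}{H(y_*)-H(E_\gamma(s))},
\end{equation}
where $H(y_*)\asymp1$ by Lemma \ref{lem:max}. In particular, $\xi\asymp1$ and $V\asymp1$ at $s=1$.

\emph{The case $\gamma<0$.}
Here $y_*=-1/\gamma$ and $y_*-E_\gamma(s)=y_*e^{\gamma s}$. Near $y_*$, the function $H'$ is Lipschitz and bounded away from zero. So \eqref{Vform} gives $V=\Theta+O(e^{\gamma s})$ for $s\ge1$. Hence
\[
a(\tau)=\lim_{\ell\to\infty}\big(\Theta(\ell-\tau)-\xi\big)
\]
exists and is bounded, and \eqref{tip1} holds. By \eqref{xi}, the $\tau$-derivative of $\Theta(\ell-\tau)-\xi$ equals $\kappa-\kappa_\gamma+b(\xi)$. Letting $\ell\to\infty$ gives $a'=\kappa-\kappa_\gamma$.

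\emph{The case $\gamma=0$.}
Since $y^2H'(y)$ is nondecreasing, $H(\infty)-H(s)\ge sH'(s)$. Thus
\begin{equation}\label{Vs}
V\le3/s .
\end{equation}
Fix $\tau$ and labels $\ell_2>\ell_1\ge\ell_0+1$. Let $\xi_i,V_i,r_i,s_i$ be the corresponding quantities at times $\sigma\le\tau$. Then $\xi_i\ge c$ at all these times.

As $\sigma\to-\infty$, we have $s_i\to\infty$, so $\xi_2-\xi_1\to0$ by \eqref{Vs}. Moreover,
\[
\frac{V_1}{V_2}=\frac{H'(s_1)}{H'(s_2)}\cdot\frac{1-r_2}{1-r_1}\to1,
\]
because $1\le H'(s_1)/H'(s_2)\le(s_2/s_1)^2$ and $\frac{d}{d\xi}\log(1-r)=-1/(3r^2)$. Therefore, by \eqref{xi}, at time $\tau$ we have
\[
\xi_2-\xi_1=\int_{-\infty}^\tau\big(b(\xi_1)-b(\xi_2)\big)\,d\sigma,\qquad
\log\frac{V_1}{V_2}=\int_{-\infty}^\tau\big(g(\xi_1)-g(\xi_2)\big)\,d\sigma .
\]
By Cauchy's mean value theorem, the quotient of the second integrand by the first is a value of $-g'/g$ between $\xi_1$ and $\xi_2$. Put $\Lambda=Ve^{\xi/3}$. Then (B3) gives
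\begin{equation}\label{Lambda}
0\le\log\frac{\Lambda(\ell_1,\tau)}{\Lambda(\ell_2,\tau)}\le\omega(\ell_1-\ell_0)\,(\xi_2-\xi_1).
\end{equation}
Here $\omega(s)=C\sup e^{-\xi/3}$, and the supremum is taken over all $u\in\cE$, all times and all labels with $\ell-\ell_0\ge s$. We have used that $\ell_1-\ell_0$ is no smaller at earlier times.

We apply \eqref{Lambda} twice. First, it shows that $Ve^{C_2\xi}$ is nondecreasing in $\ell$ for $s\ge1$, where $C_2=\frac13+\omega(1)$. Since this function is a constant multiple of $(e^{C_2\xi})_\ell$, we get $e^{C_2\xi}\ge cs$. Consequently, $\xi\to\infty$ uniformly and $\omega(s)\le Cs^{-c}$. Second, \eqref{Lambda} and \eqref{Vs} now give
\[
0\le-\partial_\ell\log\Lambda\le Cs^{-1-c}\qquad\text{for almost all } s\ge1 .
\]
So $\log\Lambda$ converges uniformly as $s\to\infty$, and its limit is bounded. Write $\lim\Lambda=b_\infty e^{-a(\tau)/3}$. Then \eqref{tip2} follows from (B2). Finally,
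\[
\partial_\tau\log\Lambda=g(\xi)-\tfrac13b(\xi)-\tfrac13(\kappa-2),
\]
and letting $\ell\to\infty$ gives $a'=\kappa-2$.
\end{proof}

At an extremum of $a$, the whole profile can be compared with the self-similar one, which satisfies $V=U(\xi)$.

\begin{lemma}\label{lem:comp}
Let $u\in\cE$ and $\tau\in\R$. Put $q=1$ if $\gamma<0$, and $q=e^{-a(\tau)/3}$ if $\gamma=0$. If $a(\sigma)\le a(\tau)$ for all $\sigma\le\tau$, then
\[
V(\ell,\tau)\le q\,U\big(\xi(\ell,\tau)\big)\qquad\text{for all }\ell>\ell_0 .
\]
If $a(\sigma)\ge a(\tau)$ for all $\sigma\le\tau$, the opposite inequality holds.
\end{lemma}

\begin{proof}
Fix $\ell$, and define $\eta(\sigma)=\xi(\ell,\sigma)+a(\sigma)-a(\tau)$ for $\sigma\le\tau$. By \eqref{xi} and Lemma \ref{lem:tip},
\[
\eta'=-U(\xi)<0,\qquad \eta(\tau)=\xi(\ell,\tau)>0 .
\]
Hence $\eta>0$, and
\[
\frac{d}{d\sigma}\log\frac{V}{U(\eta)}=U(\xi)\Big(\frac{g(\xi)}{U(\xi)}-\frac{g(\eta)}{U(\eta)}\Big).
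\]
Under the first hypothesis $\eta\le\xi$, so the right-hand side is nonpositive by (B1). Under the second hypothesis it is nonnegative.

It remains to check that $V/U(\eta)\to q$ as $\sigma\to-\infty$. For $\gamma<0$, both $V$ and $U(\eta)$ tend to $\Theta$. For $\gamma=0$, relations \eqref{tip2} and (B2) give
\[
\frac{V}{b(\eta)}=\frac{V}{b(\xi)}\cdot\frac{b(\xi)}{b(\eta)}
=(1+o(1))\,e^{-a(\sigma)/3}\,e^{(a(\sigma)-a(\tau))/3}\to q .\qedhere
\]
\end{proof}

\begin{prop}\label{prop:liouville}
If $u\in\cE$, then $u_*(t)=t/\kappa_\gamma$ and
\begin{equation}\label{ss}
e^{-(\ell-\ell_0)}=\Phi_\gamma(u/u_*)\quad\text{for }\ell>\ell_0,\qquad u_*\,e^{-\ell_0}\mu_\gamma=1 .
\end{equation}
In particular, $\cE$ has at most one element.
\end{prop}

\begin{proof}
Observe first that if $V=U(\xi)$ for all $\ell>\ell_0$ at some time, then \eqref{ss} holds at that time. Indeed, $\ell-\ell_0=\int_0^\xi d\xi'/U(\xi')$, which is the first formula by \eqref{Phi}. The second one then expresses that the total volume equals one.

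Let $\mathbf a(u)$ be the value of $a$ at the time $t=1$. By Lemma \ref{lem:tip}, $u_*(1)$ is the limit of $u(\ell,1)$ as $\ell\to\infty$, uniformly on $\cE$. So $u_*(1)$ depends continuously on $u$. By Proposition \ref{prop:comp}, so do $\xi$ and $V$ at $t=1$, for each fixed $\ell>K$. The uniform convergence in \eqref{tip1} and \eqref{tip2} now shows that $\mathbf a$ is continuous on $\cE$. Since $\xi$, $V$ and $\ell-\tau$ are invariant under scaling, the value of $a$ at the time $t=\lambda$ equals $\mathbf a(u^\lambda)$.

Let $u$ maximize $\mathbf a$ on the compact set $\cE$. Its function $a$ has a global maximum at $t=1$, so $\kappa=\kappa_\gamma$ there. By \eqref{id} and Lemma \ref{lem:comp}, at this time
\[
\big\langle(1-r)(V-U(\xi))\big\rangle=0\qquad\text{and}\qquad V\le q\,U(\xi).
\]
At a minimizer of $\mathbf a$, the same holds with the opposite inequality.

If $\gamma=0$, we conclude that $q\ge1$ at the maximizer and $q\le1$ at the minimizer. That is, $\max\mathbf a\le0\le\min\mathbf a$, so $\mathbf a\equiv0$.

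If $\gamma<0$, then $q=1$, and we conclude that $V=U(\xi)$ at $t=1$ for both extremal solutions. By \eqref{ss}, $\xi$ is then the same function of $\ell-\tau$ for both. By \eqref{tip1}, $\max\mathbf a=\min\mathbf a$.

In either case, $a$ is constant and $q=1$ for every $u\in\cE$. Hence $\kappa\equiv\kappa_\gamma$, and $u_*=t/\kappa_\gamma$ because $u_*(0+)=0$. Both parts of Lemma \ref{lem:comp} apply at every time. They give $V=U(\xi)$, and thus \eqref{ss}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
The assumptions put us in the second case of Proposition \ref{prop:bounds}. By Propositions \ref{prop:comp} and \ref{prop:liouville}, the whole family $v^\lambda$ converges, as $\lambda\to\infty$, to the solution $u$ described by \eqref{ss}. The numbers $\ell_0^\lambda(1)$ and $\theta^\lambda(1)$ converge too. For $u$, we have $\theta u_*^{1/3}=1+1/\kappa_\gamma$ and $u_*(1)=1/\kappa_\gamma$. Since $\theta^\lambda(1)^3=\lambda\theta(\lambda)^3$, this gives \eqref{lim2}.

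Next,
\[
\lambda\varphi(\lambda w,\lambda)=\int_{\{\ell\,:\,v^\lambda(\ell,1)>w\}}e^{-\ell}\,d\ell .
\]
The function $u(\cdot,1)$ is continuous, and strictly increasing for $\ell>\ell_0(1)$. Therefore the right-hand side converges, for every $w\ge0$, to $(\kappa_\gamma/\mu_\gamma)\Phi_\gamma(\kappa_\gamma w)$. The convergence is uniform, because these functions are nonincreasing in $w$ and the limit is continuous and vanishes at infinity. It holds in $L^1$ by Scheff\'e's lemma, because their integrals $m(\lambda)$ tend to one.
\end{proof}

\begin{rem}
Theorem \ref{thm:main} gives no rate of convergence. It does not cover data with power-law tails, that is, the Fr\'echet class $\gamma>0$. For unbounded $v_0$, we do not claim that \eqref{D} is necessary.
\end{rem}

\appendix

\section{Necessity of the condition on the data}\label{app}

For $\gamma<0$, the following result goes back to \cite{NP99,NP01}. For $\gamma=0$, compare \cite{NVb}. We include a proof in order to have the criterion in exactly the form \eqref{D}.

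\begin{theorem}\label{thm:nec}
Let $\eps\ge0$ and $\gamma\le0$, and let $v_0$ be bounded. If \eqref{lim1} and \eqref{lim2} hold, then $v_0$ satisfies \eqref{D}.
\end{theorem}

\begin{proof}
Let $\bar y=\sup v_0$ and $v_*(t)=h_t(\bar y)=\sup_\ell v(\ell,t)$. Since $N\to0$, the value $\bar y$ is not attained by $v_0$.

We first show that $\kappa_\gamma v_*/t\to1$. The lower limit is at least one by \eqref{lim1}. For any solution $w$ of \eqref{eq1}, write $\kappa_\gamma w/t=\rho^3$. By \eqref{lim2},
\[
t\,\frac{d}{dt}\rho^3=-(1-\rho)(\kappa_\gamma-\rho-\rho^2)+o(1)\,\rho .
\]
If $\gamma=0$, the main term is negative for all $\rho>1$, which proves the claim. If $\gamma<0$, it is positive at $\rho=1+\delta$ for small $\delta>0$. A particle with $\rho>1+\delta$ at a sufficiently late time would then keep this property forever, contrary to \eqref{cap}. The claim follows again.

Consequently, $\dot v_*\to1/\kappa_\gamma$. From some time $\tau_0$ on, we may define $\tau$, $\kappa$ and $\xi$ as before, with $v$ in place of $u$. The first equation in \eqref{xi} holds, and $\kappa\to\kappa_\gamma$. By \eqref{lim1}, for all large $L$,
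\begin{equation}\label{prof}
\xi(\tau+L,\tau)\to\xi_*(L)\quad\text{as }\tau\to\infty,\qquad\text{where }\xi_*'=U(\xi_*),\quad \xi_*(\infty)=\infty .
\end{equation}
By Lemma \ref{lem:flow}, the initial volume of a large particle is a smooth function $Y$ of its value of $\xi$ at time $\tau_0$. For some constant $A>0$,
\begin{equation}\label{Y}
\bar y-Y(\xi)\sim3Ae^{-\xi/3},\qquad Y'(\xi)\sim Ae^{-\xi/3}\qquad\text{as }\xi\to\infty .
\end{equation}

\emph{The case $\gamma<0$.}
Choose $\tau_0$ so that $\kappa-2\ge\Theta/2$ at later times. For $s>0$, let $\Delta(\tau)=\xi(\ell+s,\tau)-\xi(\ell,\tau)$. Since $\xi_\tau\le-\Theta/2$,
\[
0\le\Delta(\tau)-\Delta(\tau_0)\le\int_{\tau_0}^\tau b(\xi(\ell,\sigma))\,d\sigma\le\frac2\Theta\int_{\xi(\ell,\tau)}^\infty b(\xi')\,d\xi' .
\]
Take $\tau=\ell-L$, and let first $\ell\to\infty$ and then $L\to\infty$. By \eqref{prof}, we obtain $\Delta(\tau_0)\to\Theta s$ as $\ell\to\infty$. By \eqref{Y},
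\[
\frac{\bar y-v_0(\ell+s)}{\bar y-v_0(\ell)}\to e^{\gamma s}.
\]
This extends to negative $s$ by taking reciprocals, and gives \eqref{D} with $\alpha=-\gamma(\bar y-v_0)$.

\emph{The case $\gamma=0$.}
Choose $\tau_0$ and $L_0$ so that $\xi(\sigma+L_0,\sigma)\ge1$ for $\sigma\ge\tau_0$. Fix $S\ge1$ and $L\ge L_0+S$. Let $G$ be the flow map of the first equation in \eqref{xi} from time $\tau_0$ to time $\ell-L$, restricted to
\[
J=[\xi(\ell-S,\tau_0),\,\xi(\ell+S,\tau_0)].
\]
Along a trajectory, $G'=\exp\int g(\xi)\,d\sigma\ge1$. For two trajectories $\xi_1<\xi_2$ starting in $J$, property (B3) gives
\[
0\le\int\big(g(\xi_1)-g(\xi_2)\big)\,d\sigma\le C\int\big(b(\xi_1)-b(\xi_2)\big)\,d\sigma\le C|G(J)| .
\]
So $|J|\le|G(J)|$, and the oscillation of $\log G'$ on $J$ is at most $C|G(J)|$.

As $\ell\to\infty$, we have $|G(J)|\to\xi_*(L+S)-\xi_*(L-S)$ by \eqref{prof}. As $L\to\infty$, both $\xi_*'=b(\xi_*)$ and $\xi_*''/\xi_*'=-g(\xi_*)$ tend to zero. Taking the two limits in this order, we conclude that $|J|\to0$ and
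\[
\frac{\xi(\ell+s,\tau_0)-\xi(\ell,\tau_0)}{\xi(\ell+1,\tau_0)-\xi(\ell,\tau_0)}\to s\qquad\text{as }\ell\to\infty,\ \text{for }|s|\le S .
\]
By \eqref{Y}, the oscillation of $\log Y'$ on $J$ tends to zero. This gives \eqref{D} with $\alpha(\ell)=v_0(\ell+1)-v_0(\ell)$.
\end{proof}

\end{document}
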